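\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Ps}{\mathbb{P}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\LT}{\mathrm{LT}}
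\newcommand{\JL}{\mathrm{JL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Rlim}{Rlim}

\begin{document}

\title[Lubin--Tate theory and $K(n)$-local homotopy]{On non-abelian Lubin--Tate theory\\ via $K(n)$-local homotopy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Jacquet--Langlands correspondence for all supercuspidal representations of $GL_n$ is realized in the continuous cohomology of open subgroups of the Morava stabilizer group acting on Drinfeld's deformation rings. It is therefore realized in the rational homotopy groups of $K(n)$-local spectra. For the whole stabilizer group we prove that the rational cohomology is independent of the level. This determines the rational homotopy groups of the $K(n)$-localization of the classifying space of every finite group.
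\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a $p$-adic field of degree $d$ over $\Q_p$, with integer ring $\mO$, uniformizer $\varpi$ and residue field $k$, and let $n\geq 2$. Write $A_m$ for Drinfeld's deformation ring of the one-dimensional formal $\mO$-module of height $n$ with level $\varpi^m$ structure, and $D$ for the division algebra over $K$ of invariant $1/n$. Two kinds of cohomology are attached to these rings. The first is the $\ell$-adic cohomology of the generic fibers. It realizes the local Langlands and Jacquet--Langlands correspondences by Harris--Taylor \cite{HT}, and for $m=1$ it was computed locally, in terms of a Deligne--Lusztig variety, by Yoshida \cite{Yo}. The second is the continuous cohomology $H^i(U,A_m)$ of the open subgroups $U\subset\mO_D^\times$. For $K=\Q_p$ it governs $K(n)$-local stable homotopy theory, where $\mO_D^\times$ is called the Morava stabilizer group. For $m=0$ and $U=\mO_D^\times$ its rationalization was determined by Barthel--Schlank--Stapleton--Weinstein \cite{BSSW}, who found an exterior algebra. In this article we show that, as $m$ and $U$ vary, the second kind of cohomology contains the same supercuspidal representations as the first, coupled with the same representations of $D^\times$.

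For the precise statement, let $L$ be the completed maximal unramified extension of $K$, with integer ring $W$ and algebraic closure $\ol L$. Put $G:=GL_n(K)$, and let $\fg$ be its Lie algebra, viewed over $\Q_p$. The ring $B_m:=\Ind_{\varpi^\Z\mO_D^\times}^{D^\times}A_m$ is a product of $n$ copies of $A_m$, and $G\times D^\times$ acts on $\bigcup_mB_m$. Hence
\[\mH^i:=\varinjlim_{U,m}H^i(U,B_m)\otimes_W\ol L\]
is a smooth representation of $G/\varpi^\Z\times D^\times/\varpi^\Z$. Define integers $b_j$, with $b_j=0$ for $j<0$, by
\[\sum_jb_jt^j=(1+t)\prod_{i=1}^{n-1}(1+t^{2i-1})\prod_{i=1}^{n}(1+t^{2i-1})^{d-1}.\]

\begin{theorem}\label{main1}
\begin{enumerate}
\item {\rm (Theorem \ref{JL})} Let $\pi$ be an irreducible supercuspidal representation of $G/\varpi^\Z$, and $\JL(\pi)$ its Jacquet--Langlands transfer to $D^\times$. For every $i$,
\[\Hom_G(\pi,\mH^i)\cong\bigl(\JL(\pi)^\vee\bigr)^{\oplus\, n\,b_{i-n+1}}.\]
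In particular, supercuspidal representations first occur in degree $n-1$, and the supercuspidal part of $\mH^{n-1}$ is $\bigoplus_\pi(\pi\otimes\JL(\pi)^\vee)^{\oplus n}$.
\item {\rm (Theorem \ref{level})} For every $m$ and $i$, the inclusion $A_0\subset A_m$ induces an isomorphism
\[H^i(\mO_D^\times,A_0)\otimes\Q\cong H^i(\mO_D^\times,A_m)\otimes\Q,\]
and both sides are isomorphic to $H^i(\fg,\Q_p)\otimes_{\Q_p}L$.
\end{enumerate}
\end{theorem}

Now take $K=\Q_p$. Let $S_{K(n)}$ be the $K(n)$-local sphere. By \cite{BSSW}, the ring $\pi_*S_{K(n)}\otimes\Q$ is an exterior $\Q_p$-algebra on classes of degrees $-1,-3,\ldots,1-2n$. Let $E$ be Morava $E$-theory of height $n$ over $\F_{p^n}$. If $U\subset\mO_D^\times$ is open and normal in $D^\times$, then $F_U:=E^{hU}$ is a finite Galois extension of $S_{K(n)}$ (\cite{DH}, \cite{Ro}). Let $V_m$ be the finite abelian group with character group $(p^{-m}\Z/\Z)^n$. We call a class in $F_U^i(BV_m)\otimes\Q$ \emph{essential} if it restricts to zero on every proper subgroup of $V_m$. We call a representation of $GL_n(\Z/p^m)$ \emph{cuspidal} if it has no invariants under the unipotent radical of any proper standard parabolic subgroup, and we write $e_m$ for the projector onto the cuspidal part.

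\begin{theorem}\label{main2}
\begin{enumerate}
\item For every finite group $\Gamma$, the module $\pi_*L_{K(n)}\Sigma^\infty_+B\Gamma\otimes\Q$ is free over $\pi_*S_{K(n)}\otimes\Q$. It has a basis in degree $0$, indexed by the conjugacy classes of abelian $p$-subgroups of $\Gamma$ of rank at most $n$.
\item Let $Z^i_{U,m}$ be the space of essential classes in $F_U^i(BV_m)\otimes\Q$, with scalars extended from $W(\F_{p^n})$ to $\ol L$. As representations of $GL_n(\Z/p^m)\times D^\times$,
\[\Ind_{p^\Z\mO_D^\times}^{D^\times}e_mZ^i_{U,m}\cong\bigoplus_\pi\bigl(e_m\pi\otimes(\JL(\pi)^\vee)^U\bigr)^{\oplus\, n\,b_{i-n+1}},\]
where $\pi$ runs through the irreducible supercuspidal representations of $G/p^\Z$.
\end{enumerate}
\end{theorem}

For example, let $m=1$ and let $U$ be the maximal pro-$p$ subgroup of $\mO_D^\times$. Then each irreducible cuspidal representation of $GL_n(\F_p)$ occurs in $Z^{n-1}_{U,1}$ exactly $n$ times, as it does in the middle cohomology of the Deligne--Lusztig variety in \cite{Yo}. By Theorem \ref{main1}(ii), none occurs in $Z^i_{U,1}$ when $U=\mO_D^\times$. So the correspondence becomes visible only after extending the sphere.

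The difficulty in Theorem \ref{main1}(i) is that $A_m[1/p]$ consists of the \emph{bounded} functions on a space that is not quasi-compact. The isomorphism with the Drinfeld tower decomposes the cohomology into contributions from infinitely many cells of the building of $G$. It is not enough to know that the distant cells contribute torsion, because a product of torsion groups of unbounded exponent has infinite rank. Our main step (Proposition \ref{far}) shows that a unipotent radical acts trivially on the contribution of each distant cell, up to a power of $p$ that does not depend on the cell. This is an integral $p$-adic counterpart of the argument that keeps cuspidal representations away from the boundary strata in \cite{Yo}. It lets us replace bounded functions by all analytic functions, whose group cohomology can be expressed through de Rham cohomology.

The passage between the towers in Section 3 is the method of \cite{BSSW}, and Theorem \ref{main1}(ii) is a direct extension of their argument. The de Rham cohomology of the towers was related to the Jacquet--Langlands correspondence by Dospinescu--Le Bras \cite{DL} and Colmez--Dospinescu--Nizio\l\ \cite{CDN} for $n=2$, and by Junger \cite{Ju} in depth zero; see also \cite{DN}. Salch and Strauch \cite{SS} realized the correspondence in homotopy theory by an $\ell$-adic construction, whereas our spectra lie in the $K(n)$-local category at $p$ itself.

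We use the known $\ell$-adic realization of $\JL$ only through an alternating sum, for which Strauch \cite{St} gave a local proof. We do not construct an action of the Weil group, so the multiplicity $n$ is the only trace here of the Langlands parameter. We also do not determine the constituents of $\mH^i$ that are neither supercuspidal nor fixed by $\mO_D^\times$.

\medskip
\noindent{\bf Notation.} Group cohomology is continuous, and $A_m$ has the topology defined by its maximal ideal. For a profinite set $S$, we write $C(S,-)$ for continuous functions. We put $H_0:=GL_n(\mO)$ and $H_m:=1+\varpi^mM_n(\mO)$ for $m\geq1$. Smooth vectors are denoted by $(-)^{\sm}$. We fix a prime $\ell\neq p$ and a field isomorphism $\ol L\cong\ol\Q_\ell$.

A map of complexes in degrees $\geq0$ is an \emph{isogeny} if each cohomology group of its cone is killed by a power of $p$. A family of maps is a \emph{uniform isogeny} if, in each degree, one power works for the whole family. Products, sequential derived limits and cosimplicial totalizations preserve uniform isogenies, with bounds depending only on the given ones.

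\section{The Lubin--Tate and Drinfeld towers}

\subsection{The two towers}\label{towers}
We recall from \cite{Dr1} that $A_0=W[[T_1,\ldots,T_{n-1}]]$, and that $A_m$ is a finite free $A_0$-algebra which is \'etale after inverting $p$. Let $X_m$ and $\LT_m$ be the rigid generic fibers of $\Spf A_m$ and $\Spf B_m$. The spaces $\LT_m$ form the Lubin--Tate tower modulo $\varpi^\Z$.

Let $\Omega\subset\Ps^{n-1}_L$ be the complement of the $K$-rational hyperplanes. For $U\subset\mO_D^\times$ open, let $\Sigma_U$ be the Drinfeld space of level $U$ modulo $\varpi^\Z$ (\cite{Dr2}). It is a smooth Stein space of dimension $n-1$ with a continuous $G$-action and an equivariant finite \'etale map to $\Omega$. For $U=\mO_D^\times$ it consists of $n$ copies of $\Omega$. Until Section 6 we take $U$ normal in $D^\times$; such subgroups are cofinal.

\begin{theorem}[\cite{Fa}, \cite{FGL}, \cite{SW}]\label{dual}
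There is a diamond $\mathcal M$ over $L$ with a continuous action of $G\times D^\times$, which is equivariantly the limit of both towers. It is an $H_m$-torsor over $\LT_m$ and a $U$-torsor over $\Sigma_U$.
\end{theorem}

Thus we have two presentations of one stack:
\begin{equation}\label{stack}
\mX_{m,U}:=[\LT_m/U]\cong[\Sigma_U/H_m].
\end{equation}
For $U=\mO_D^\times$, taking a connected component gives $[X_m/\mO_D^\times]\cong[\Omega/H_m]$, compatibly in $m$. We normalize the actions so that the diagonal $K^\times$ acts trivially.

\subsection{A covering indexed by the building}\label{cover}
Deligne's formal model of $\Omega$ is covered by affine opens indexed by the closed simplices of the building of $PGL_n(K)$, and they intersect as the simplices do. Let $I_r$ be the set of ordered $(r+1)$-tuples of chambers with a common vertex. For $x\in I_r$, let $\Spf R_x$ be the intersection of the corresponding affine opens, taken over $W$. Let $\Omega_x$ be its generic fiber, and $\Sigma_x\subset\Sigma_U$ the inverse image of $\Omega_x$. These are smooth affinoids, and $\coprod_{x\in I_\bullet}\Sigma_x$ is the \v Cech nerve of a locally finite covering of $\Sigma_U$.

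The group $G$ has finitely many orbits on each $I_r$. Its center acts trivially, and the stabilizers are open and compact modulo the center. The ring $\mO^+(\Sigma_x)$ of power-bounded functions is topologically finitely generated over $W$. By continuity, some open subgroup of $G$ therefore acts trivially on $\mO^+(\Sigma_x)/p^2$.

\subsection{Supercuspidal representations}
A smooth representation $V$ of $G/\varpi^\Z$ over $\ol L$ has a functorial direct summand $V_\cusp$. It is a sum of irreducible supercuspidal representations, and its complement has no supercuspidal subquotient. We need the following form of non-abelian Lubin--Tate theory. It is proved for the Lubin--Tate tower in \cite{HT} and \cite{St}, and transferred to the Drinfeld tower by \cite{Fa}, \cite{FGL}; see also \cite{Ha}.

\begin{theorem}\label{ladic}
For an irreducible supercuspidal representation $\pi$ of $G/\varpi^\Z$, we have an equality of virtual representations of $D^\times$:
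\[\sum_i(-1)^i\bigl[\Hom_G(\pi,H^i_c(\Sigma_U,\ol\Q_\ell))\bigr]=(-1)^{n-1}n\,\bigl[(\JL(\pi)^\vee)^U\bigr].\]
Here the cohomology is taken over a completed algebraic closure of $L$.
\end{theorem}

\begin{definition}
A smooth representation of $H_0$ is \emph{cuspidal} if it has no non-zero $N(\mO)$-invariants, for the unipotent radical $N$ of any proper standard parabolic subgroup. We let $e_m$ be the central idempotent of the group algebra of $H_0/H_m$ that projects onto the cuspidal representations.
\end{definition}

The condition is stable under field automorphisms, so $e_m\in\Q[H_0/H_m]$. We let $e_m$ act on smooth representations of $H_0$ through the projection onto $H_m$-invariants.

\begin{lemma}\label{types}
Let $V$ be a smooth representation of $G/\varpi^\Z$. Then $e_mV\subset V_\cusp$ for all $m$. If $e_mV=0$ for all $m$, then $V_\cusp=0$.
\end{lemma}

\begin{proof}
By Mackey's formula, the compact induction of a representation $\lambda$ of an open, compact modulo center subgroup $J$ has vanishing Jacquet modules if and only if $\lambda^{J\cap N}=0$ for the unipotent radicals $N$ of all proper parabolic subgroups. Every parabolic subgroup is $H_0$-conjugate to a standard one. Taking $J=\varpi^\Z H_0$ gives the first assertion.

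By \cite{BK}, an irreducible supercuspidal $\pi$ is compactly induced from such a pair $(J,\lambda)$. We may assume that the maximal compact subgroup $J_0$ of $J$ lies in $H_0$. Then $\Ind_{J_0}^{H_0}\lambda$ is cuspidal by Mackey's formula, and it maps non-trivially to $\pi$. This gives the second assertion.
\end{proof}

\section{Passing between the towers}

We use the sheaves $\hO^+$ and $\hO=\hO^+[1/p]$ on the $v$-site \cite{Sc2}. If a profinite group $J$ acts continuously on a rigid space $V$ over $L$, then $R\Gamma([V/J],-)$ is the totalization of $R\Gamma(V\times J^\bullet,-)$. If $V$ is affinoid, the cohomology of $\hO$ is obtained from that of $\hO^+$ by inverting $p$.

Let $\eps\in H^1(\mathrm{Gal}(\ol L/L),\Z_p)$ be the logarithm of the cyclotomic character. It defines a class on every stack over $L$. For a complex or graded group $P$ we put $P[\eps]:=P\oplus P[-1]$.

\subsection{Affinoids}
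Let $V$ be a smooth affinoid over $L$, and $R\subset\mO^+(V)$ an open $W$-subalgebra. For a profinite set $S$, the inclusion of functions and its product with $\eps$ give a natural map
\[\alpha_{R,S}:C(S,R)[\eps]\longrightarrow R\Gamma(V\times S,\hO^+).\]

\begin{lemma}\label{aff}
The maps $\alpha_{R,S}$ form a uniform isogeny as $S$ varies. Consequently the maps
\[R\Gamma(J,R)[\eps]\longrightarrow R\Gamma([V/J],\hO^+)\]
form a uniform isogeny as $J$ runs through the profinite groups acting continuously on $(V,R)$.
\end{lemma}

\begin{proof}
First let $S$ be a point. Over the completion $\mathbf C$ of $\ol L$, the $i$-th cohomology of $\hO$ is $\Omega^i(V)\widehat\otimes_L\mathbf C(-i)$. Tate's computation of the Galois cohomology of $\mathbf C(-i)$ then shows that $\alpha_{R,S}$ is a quasi-isomorphism after inverting $p$ (\cite[\S6]{Sc1}). Its cone is derived $p$-complete, so the cohomology groups of the cone are derived $p$-complete and torsion. Each is therefore killed by a power of $p$ (\cite[Tag 0CQY]{Stacks}).

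For general $S$, the complex $R\Gamma(V\times S,\hO^+)$ is uniformly isogenous to the completed tensor product of $R\Gamma(V,\hO^+)$ with $C(S,\Z_p)$. Indeed this holds for affinoid perfectoid spaces, on which the higher cohomology of $\hO^+$ is almost zero, and it follows for $V$ by taking a hypercovering. Since $C(S,\Z_p)$ is the completion of a free module, the bounds for a point give bounds for all $S$. The last assertion follows by totalization.
\end{proof}

\begin{lemma}\label{finite}
Let $R'$ be a finite free $R$-algebra such that the map $R'\to\Hom_R(R',R)$ given by the trace form has cokernel killed by $p^a$. Let $f:V'\to V$ be the resulting finite \'etale covering. Then the bounds for $\alpha_{R',S}$ depend only on $a$ and on the bounds for $\alpha_{R,S}$.
\end{lemma}

\begin{proof}
We have $Rf_*\hO^+=f_*\hO^+$. The map $\hO^+\otimes_RR'\to f_*\hO^+$ is injective. Its cokernel is killed by $p^a$, because traces of power-bounded functions are power-bounded. So up to this error $\alpha_{R',S}$ is a direct sum of copies of $\alpha_{R,S}$.
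\end{proof}

\begin{lemma}\label{stein}
Let $Z$ be a smooth Stein space over $L$ with a continuous action of a profinite group $J$, and with a Stein exhaustion by $J$-stable affinoids $Z(r)$. Then $H^*(J,\mO(Z))[\eps]\cong H^*([Z/J],\hO)$.
\end{lemma}

\begin{proof}
Invert $p$ in Lemma \ref{aff} for each $Z(r)$, and take the derived limit. The transition maps between the Banach spaces $C(S,\mO(Z(r)))$ have dense image, so their derived limit is $C(S,\mO(Z))$.
\end{proof}

\subsection{The deformation rings}

\begin{proposition}\label{LTside}
The map $R\Gamma(U,A_m)[\eps]\to R\Gamma([X_m/U],\hO^+)$ is an isogeny. Hence there are isomorphisms
\[H^*(U,B_m)[\eps]\otimes\Q\cong H^*(\mX_{m,U},\hO^+)\otimes\Q,\]
compatible with the action of $G\times D^\times$ as $m$ and $U$ vary.
\end{proposition}

\begin{proof}
For $e$ prime to $p$, let $X_0(e)\subset X_0$ be the polydisc $|T_i|^e\leq|\varpi|$. It is the locus where $|f|^e\leq|\varpi|$ for all $f$ in the maximal ideal of $A_0$, so it is $U$-stable. With $v(\varpi)=1$, its ring of power-bounded functions is
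\[R_e=\Bigl\{\sum_\beta c_\beta T^\beta\Bigm| c_\beta\in L,\ \ 0\leq v(c_\beta)+|\beta|/e\to\infty\Bigr\}.\]

We claim that the maps $\alpha_{R_e\otimes_{A_0}A_m,S}$ form a uniform isogeny in $e$ and $S$. Apply Lemma \ref{aff} to the closed unit polydisc over $L$. The different of $L(\varpi^{1/e})/L$ divides $p$, so Lemma \ref{finite} gives bounds independent of $e$ for the closed unit polydisc over $L(\varpi^{1/e})$. This polydisc is a Galois covering of $X_0(e)$ of degree $e$. As $e$ is prime to $p$, taking invariants gives the same bounds for $R_e$. Lemma \ref{finite} for the base change of $A_0\to A_m$ now proves the claim.

The affinoids $X_0(e)$ exhaust $X_0$. It remains to see that
\[C(S,A_m)=\Rlim_eC(S,R_e\otimes_{A_0}A_m),\]
and as $A_m$ is finite free we may take $m=0$. The map $A_0\to R_e/p^s$ kills a power of the maximal ideal. In the other direction, an element of $R_{e'}$ has integral coefficients in degrees $<e'$, so truncation defines a map $R_{e'}\to A_0/(T)^{e'}$. The terms of degree $\geq e'$ have valuation at least $e'/e-1$ in $R_e$. Hence $R_{e'}\to R_e/p^s$ factors through the truncation for large $e'$. The pro-system $\{R_e/p^s\}_{e,s}$ is thus isomorphic to the system of discrete quotients of $A_0$, which gives the required equality.

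The compatibility with $G\times D^\times$ holds because all maps are induced by $B_m\subset\hO^+(\mathcal M)$ and by $\eps$.
\end{proof}

\subsection{Independence of the level}

\begin{proposition}\label{omega}
The map $R\Gamma(H_m,W)[\eps]\to R\Gamma([\Omega/H_m],\hO^+)$ is an isogeny.
\end{proposition}

\begin{proof}
For each $r$, the pairs $(\Omega_x,R_x)$ with $x\in I_r$ fall into finitely many isomorphism classes. By Lemma \ref{aff}, it is enough to show that
\begin{equation}\label{cech}
0\to C(S,W)\to\prod_{x\in I_0}C(S,R_x)\to\prod_{x\in I_1}C(S,R_x)\to\cdots
\end{equation}
is exact for every profinite set $S$. The terms are complete and torsion-free, so we may reduce modulo $\varpi$.

The structure sheaf of Deligne's model over $\mO$ has global sections $\mO$ and no higher cohomology (\cite{GK2}). So the augmented \v Cech complex of its special fiber over $k$ is exact. The terms of that complex are countable products of countable discrete $k$-vector spaces. Its differentials are strict by the open mapping theorem, and it therefore splits by continuous linear maps. It thus remains exact after completed tensor product with $C(S,\ol k)$. The result is \eqref{cech} modulo $\varpi$.
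\end{proof}

\begin{theorem}\label{level}
Theorem \ref{main1}(ii) holds.
\end{theorem}

\begin{proof}
Apply Propositions \ref{LTside} and \ref{omega} to $[X_m/\mO_D^\times]\cong[\Omega/H_m]$, invert $p$, and divide by the image of multiplication by $\eps$. We obtain
\[H^*(\mO_D^\times,A_m)\otimes\Q\cong H^*(H_m,W)\otimes\Q,\]
compatibly in $m$. By Lazard \cite{La} the right side is $H^*(\fg,\Q_p)^{H_m}\otimes L$. The group $H_m$ acts trivially on $H^*(\fg,\Q_p)$, because it acts through a connected algebraic group with Lie algebra $\fg$.
\end{proof}

\section{Uniform vanishing at infinity}

\subsection{A lemma on pro-$p$ groups}
The point of the following lemma is that its bound does not depend on the order.

\begin{lemma}\label{koszul}
Let $\mathfrak o$ be a $\Z_p$-order in $M_n(K)$, let $t\geq3$, and put $Q:=1+p^t\mathfrak o$. Let $M$ be a $p$-adically complete torsion-free $\Z_p$-module with a continuous action of $Q$ that is trivial on $M/p^2$. Let $\psi$ be a non-trivial continuous character of $Q$ of finite order, and let $M(\psi)$ be the twist of $M\otimes\Z_p[\psi]$ by $\psi$. Then $p$ kills $H^*(Q,M(\psi))$.
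\end{lemma}

\begin{proof}
The group $Q$ is uniform, and $[Q,Q]\subset1+p^{2t}\mathfrak o=Q^{p^t}$. Let $\gamma_1,\ldots,\gamma_h$ be a minimal set of topological generators, and let $\fm$ be the maximal ideal of $\Lambda:=\Z_p[[Q]]$. For such a group, $\mathrm{gr}_\fm\Lambda$ is the commutative polynomial ring over $\F_p$ on the symbols of $p,\gamma_1-1,\ldots,\gamma_h-1$ (\cite[Ch.~7]{DDMS}, \cite[\S3]{Ve}).

The Koszul complex on the last $h$ symbols resolves $\mathrm{gr}\,\Z_p$. It lifts to a free resolution $\Lambda\otimes\bigwedge^\bullet\Z_p^h$ of $\Z_p$ (\cite[V.2.1]{La}). The matrices of the differentials are congruent modulo $\fm^2$ to the Koszul matrices in the $\gamma_i-1$. We compute $H^*(Q,M(\psi))$ by applying $\Hom_\Lambda(-,M(\psi))$.

Let $\zeta$ generate the image of $\psi$. Then $\lambda:=\zeta-1$ is a uniformizer of $\Z_p[\psi]$. On $M(\psi)$ we have $\gamma-1\equiv\psi(\gamma)-1$ modulo $p^2$. So $\fm$ acts by operators divisible by $\lambda$, and $\fm^2$ by operators divisible by $\lambda^2$. The differential of our complex is therefore $\lambda\partial$, where $\partial^2=0$ and $\partial$ reduces modulo $\lambda$ to the Koszul differential on the scalars $(\psi(\gamma_i)-1)/\lambda$.

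Some $\psi(\gamma_i)$ generates the image of $\psi$, so one of these scalars is a unit. Hence $\partial$ is exact modulo $\lambda$, and by completeness it is exact. The cohomology of $\lambda\partial$ is then $\mathrm{Im}\,\partial/\lambda\,\mathrm{Im}\,\partial$, which is killed by $\lambda$ and so by $p$.
\end{proof}

\subsection{The distant cells}
Fix $U$, $m\geq1$ and $r$. For $x\in I_r$, put $M_x:=\mO^+(\Sigma_x)$, and let $J_x$ be the stabilizer of $x$ in $H_m$.

\begin{proposition}\label{far}
There is an integer $c$ with the following property. Each $H_0$-orbit in $I_r$, with finitely many exceptions, contains an element $x$ for which there is a standard maximal parabolic subgroup, with unipotent radical $N$, such that $N(\mO)$ fixes $x$ and
\[p^c(\gamma-1)H^*(J_x,M_x)=0\qquad\text{for all }\gamma\in N(\mO).\]
\end{proposition}

\begin{proof}
We may treat one orbit $Gx_0$ at a time. Let $S_0$ be the compact open group of elements with unit determinant that fix $x_0$. Choose $t\geq3$ so that $P:=1+p^tM_n(\mO)$ lies in $H_m\cap S_0$ and acts trivially on $M_{x_0}/p^2$.

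By the Cartan decomposition, each $H_0$-orbit in $Gx_0$ contains an element $x=ak_0x_0$ with
\[k_0\in H_0,\qquad a=\mathrm{diag}(\varpi^{a_1},\ldots,\varpi^{a_n}),\qquad 0=a_1\leq\cdots\leq a_n.\]
Since $k_0$ normalizes $P$, the group $aPa^{-1}$ fixes $x$ and acts trivially on $M_x/p^2$. Excluding finitely many orbits, we may assume that $\varpi^{a_{b+1}-a_b}\in p^t\mO$ for some $b$. Let $N$ be the upper block unipotent group of type $(b,n-b)$. Put $y:=\mathrm{diag}(1_b,p^t1_{n-b})$ and
\[J':=P\cap aPa^{-1},\qquad Q:=yPy^{-1}\cap aPa^{-1}.\]

Then $Q=1+p^t\mathfrak o$ for the order $\mathfrak o=yM_n(\mO)y^{-1}\cap aM_n(\mO)a^{-1}$, and $Q$ acts trivially on $M_x/p^2$. By the choice of $b$, the conditions on matrix entries defining $J'$ and $Q$ agree outside the upper right block. In that block the entries range over $p^t\mO$ for $J'$, and over $\mO$ for $Q$. Hence $N(\mO)\subset Q$, and reduction modulo $p^t$ identifies $Q/J'$ with the abelian group $\Delta:=N(\mO/p^t)$.

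By Shapiro's lemma, $H^*(J',M_x)=H^*(Q,M_x\otimes\Z_p[\Delta])$, with $\Delta$ acting through $\Z_p[\Delta]$. After adjoining the $p^t$-th roots of unity, $\Z_p[\Delta]$ embeds in the sum of the characters of $\Delta$, with cokernel killed by $|\Delta|$. The summand of the trivial character has trivial $\Delta$-action. The cohomology of every other summand is killed by $p$, by Lemma \ref{koszul}. Therefore $p|\Delta|(\gamma-1)$ kills $H^*(J',M_x)$ for all $\gamma\in N(\mO)$.

Finally, $J'\subset J_x$ has index at most $[H_0:P][S_0:P]$, and the index kills the kernel of the $N(\mO)$-equivariant restriction $H^*(J_x,M_x)\to H^*(J',M_x)$. This index and $|\Delta|$ are bounded independently of $x$.
\end{proof}

\subsection{Removing the boundedness condition}

\begin{theorem}\label{bounded}
For each $U$ and $i$, the map of smooth $G$-representations
\[\varinjlim_mH^i(\mX_{m,U},\hO^+)\otimes_W\ol L\longrightarrow\varinjlim_mH^i(\mX_{m,U},\hO)\otimes_L\ol L\]
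is an isomorphism on supercuspidal parts.
\end{theorem}

\begin{proof}
The $H_m$-invariants of the two limits are their $m$-th terms. By Lemma \ref{types}, applied to the kernel and the cokernel, it suffices to show that
\[e_m\bigl(H^i(\mX_{m,U},\hO^+)\otimes\Q\bigr)\longrightarrow e_mH^i(\mX_{m,U},\hO)\]
is bijective for each $m\geq1$. We use the presentation $[\Sigma_U/H_m]$. The covering of Section \ref{cover} gives first quadrant spectral sequences for both sheaves, equivariant for $H_0/H_m$.

For an $H_0$-orbit $o\subset I_r$, which is a finite set, put
\[P^s_o:=H^s\Bigl(\Bigl[\coprod_{x\in o}\Sigma_x\big/H_m\Bigr],\hO^+\Bigr).\]
The map on $E_1^{r,s}$ is
\begin{equation}\label{prod}
\Bigl(\prod_oP^s_o\Bigr)\otimes\Q\longrightarrow\prod_o(P^s_o\otimes\Q).
\end{equation}
For any $x\in o$, the $H_0/H_m$-module $P^s_o$ is induced from $H^s([\Sigma_x/J_x],\hO^+)$.

The affinoids $\Sigma_x$ fall into finitely many isomorphism classes, so Lemma \ref{aff} applies to them uniformly. With Proposition \ref{far}, this gives $c'$ such that, for almost all $o$ and suitable $x$ and $N$, the operators $p^{c'}(\gamma-1)$ with $\gamma\in N(\mO)$ kill $H^s([\Sigma_x/J_x],\hO^+)$.

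Put $g:=|H_0/H_m|$, so that $ge_m\in\Z[H_0/H_m]$. Let $\nu$ be the sum of the elements of $\ol N:=N(\mO/\varpi^m)$. By the definition of cuspidality, $e_m\nu=0$. Hence for $z\in H^s([\Sigma_x/J_x],\hO^+)$ we have
\[p^{c'}|\ol N|\,(ge_m)z=p^{c'}(ge_m)\nu z=0.\]
Since $e_m$ is central and $|\ol N|$ divides $g$, the single operator $p^{c'}g\cdot ge_m$ kills $P^s_o$ for almost all $o$. After applying $e_m$, both sides of \eqref{prod} are thus the same finite product. The theorem follows by comparing the spectral sequences.
\end{proof}

\section{De Rham cohomology}

In this section $\Sigma:=\Sigma_U$.

\subsection{From group cohomology to de Rham cohomology}

\begin{proposition}\label{lie}
There is a spectral sequence of smooth representations of $G\times D^\times$
\[E_2^{i,j}=\bigl(H^i_\dR(\Sigma)^\sm\bigr)^{\oplus b_j}\ \Longrightarrow\ \varinjlim_mH^{i+j}(H_m,\mO(\Sigma)).\]
\end{proposition}

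\begin{proof}
Choose a Stein exhaustion of $\Sigma$ by $H_0$-stable affinoids $\Sigma(r)$. Let $\Sigma(r)^\dagger$ be the corresponding overconvergent affinoids. For $Z=\Sigma$ or $\Sigma(r)^\dagger$, we first compute the Lie algebra cohomology $H^*(\fg,\mO(Z))$ by the standard Hochschild--Serre argument for a transitive infinitesimal action.

The map $\Sigma\to\Ps^{n-1}$ is \'etale and equivariant, so $\fg\otimes_{\Q_p}\mO_Z$ surjects onto the tangent bundle. Its kernel $\fk$ is a bundle of Lie algebras. Filter the Chevalley--Eilenberg complex by the powers of the ideal generated by $\Omega^1_Z\subset\fg^\vee\otimes\mO_Z$. This gives a spectral sequence whose term $E_1^{i,j}$ is the space of sections of $\Omega^i_Z\otimes H^j(\fk)$. The differential $d_1$ is defined by the connection on $H^j(\fk)$ that the action of $\fg$ induces.

The bundle $H^j(\fk)$ comes from a bundle on $\Ps^{n-1}$ that is homogeneous for $(\mathrm{Res}_{K/\Q_p}GL_n)_L$. The stabilizer of a point is connected, so it acts trivially on the cohomology of its own Lie algebra. Hence $H^j(\fk)$ is trivialized by invariant sections, and these are horizontal. A geometric fiber of $\fk$ is $\mathfrak p\oplus\mathfrak{gl}_n^{\,d-1}$, where $\mathfrak p$ is parabolic of type $(1,n-1)$. Since $H^*(\mathfrak p)=H^*(\mathfrak{gl}_1\oplus\mathfrak{gl}_{n-1})$, the rank of $H^j(\fk)$ is $b_j$. We obtain
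\begin{equation}\label{HS}
E_2^{i,j}=H^i_\dR(Z)^{\oplus b_j}\ \Longrightarrow\ H^{i+j}(\fg,\mO(Z)).
\end{equation}

For $Z=\Sigma(r)^\dagger$ the terms are finite dimensional by \cite{GK1}. They are smooth for $H_0$: finitely many classes are represented on one affinoid neighborhood, where an open subgroup acts by exponentials of elements of $\fg$, and these act trivially on cohomology by Cartan's formula. The sequence \eqref{HS} for $\Sigma$ is therefore an inverse limit of spectral sequences of finite dimensional smooth $H_0$-representations. It remains a spectral sequence after taking $H_m$-invariants.

On the Banach space $\mO(\Sigma(r))$ an open subgroup of $H_m$ acts analytically. Lazard's comparison theorem, in the form of \cite{Ta} and \cite{RR}, gives a natural isomorphism
\[H^*(H_m,\mO(\Sigma(r)))\cong H^*(\fg,\mO(\Sigma(r)))^{H_m}.\]
The pro-systems $\{\mO(\Sigma(r))\}$ and $\{\mO(\Sigma(r)^\dagger)\}$ are isomorphic, so these cohomology groups satisfy the Mittag-Leffler condition in $r$. In the limit, $H^*(H_m,\mO(\Sigma))\cong H^*(\fg,\mO(\Sigma))^{H_m}$. Taking the union over $m$ finishes the proof.
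\end{proof}

\subsection{The supercuspidal part}

\begin{lemma}\label{trace}
Let $f$ be an automorphism of a smooth affinoid $V$ over $L$. The alternating traces of $f$ on the overconvergent de Rham cohomology of $V$ and on its geometric $\ell$-adic cohomology are the same rational number.
\end{lemma}

\begin{proof}
In Ayoub's category of rigid analytic motives over $L$ with rational coefficients, the motive of $V$ is compact, compact objects are dualizable, and the unit object has endomorphism ring $\Q$ (\cite{Ay1}, \cite{Ay2}). Both cohomology theories come from tensor functors on the compact objects (\cite{LV}, \cite{BV}). So both numbers equal the categorical trace of $f$.
\end{proof}

\begin{proposition}\label{dR}
For an irreducible supercuspidal representation $\pi$ of $G/\varpi^\Z$,
\[\Hom_G\bigl(\pi,H^i_\dR(\Sigma)^\sm\otimes_L\ol L\bigr)\cong
\begin{cases}\bigl((\JL(\pi)^\vee)^U\bigr)^{\oplus n}&(i=n-1),\\0&(i\neq n-1).\end{cases}\]
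\end{proposition}

\begin{proof}
We extend scalars to $\ol L$ throughout. The affinoids $\Sigma_x$ with $x\in I_0$ form a locally finite covering of the Berkovich space of $\Sigma$ by compact sets. Its alternating \v Cech complex has finite length. It gives spectral sequences converging to $H^*_{\dR,c}(\Sigma)$ and to $H^*_\dR(\Sigma)$. Their $E_1$-terms are respectively the direct sum and the product of the overconvergent de Rham cohomology groups of the intersections, twisted by orientation characters. As in the proof of Proposition \ref{lie}, these groups are finite dimensional smooth representations of the stabilizers, and we may pass to smooth vectors in the second spectral sequence.

The map on $E_1$-terms is then a finite sum of maps from a compact induction to the corresponding smooth induction. Each is an isomorphism on $\Hom_G(\pi,-)$, because the matrix coefficients of $\pi$ have compact support modulo the center. This functor is exact, so
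\[\Hom_G(\pi,H^i_{\dR,c}(\Sigma))\cong\Hom_G(\pi,H^i_\dR(\Sigma)^\sm).\]
Since $\Sigma$ is Stein of dimension $n-1$, the right side vanishes for $i>n-1$. The left side vanishes for $i<n-1$, because vector bundles on $\Sigma$ have no compactly supported cohomology below degree $n-1$ by Serre duality \cite{Be}.

The $\ell$-adic cohomology with compact supports has the analogous spectral sequence. By Lemma \ref{trace}, each intersection contributes the same virtual representation of its stabilizer in $G\times D^\times$ in the two theories. Hence $\sum_i(-1)^i[\Hom_G(\pi,H^i_{\dR,c}(\Sigma))]$ equals the sum in Theorem \ref{ladic}. As $D^\times$ acts through a finite quotient, this determines the remaining degree.
\end{proof}

\begin{theorem}\label{JL}
Theorem \ref{main1}(i) holds.
\end{theorem}

\begin{proof}
Proposition \ref{LTside}, Theorem \ref{bounded}, and Lemma \ref{stein} for $[\Sigma_U/H_m]$ give an equivariant isomorphism
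\[\Bigl(\varinjlim_mH^*(U,B_m)\otimes_W\ol L\Bigr)_\cusp[\eps]\ \cong\ \Bigl(\varinjlim_mH^*(H_m,\mO(\Sigma_U))\otimes_L\ol L\Bigr)_\cusp[\eps].\]
It commutes with multiplication by $\eps$, so we can remove $[\eps]$ by dividing by the image of that map. Now apply $\Hom_G(\pi,-)$ to the spectral sequence of Proposition \ref{lie}. By Proposition \ref{dR} only the column $i=n-1$ survives. Therefore
\[\Hom_G(\pi,\mH^i)^U\cong\bigl((\JL(\pi)^\vee)^U\bigr)^{\oplus\,n\,b_{i-n+1}}\]
for every $U$. Smooth representations of the compact group $D^\times/\varpi^\Z$ are semisimple, and the theorem follows.
\end{proof}

\begin{remark}
Theorem \ref{bounded} fails outside the supercuspidal part. For $U=\mO_D^\times$, the source is finite dimensional by Theorem \ref{level}. In degree $1$ the target contains the infinite dimensional space $H^1_\dR(\Omega)^\sm$, by Proposition \ref{lie}.
\end{remark}

\section{$K(n)$-local homotopy groups}

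From now on $K=\Q_p$.

\subsection{Review of character theory and descent}
Put $W':=W(\F_{p^n})$ and $\G_n:=\mO_D^\times\rtimes\mathrm{Gal}(\F_{p^n}/\F_p)$. Let $A'_m$ be the deformation ring with level $p^m$ structure of the Honda formal group over $\F_{p^n}$. It is a profinite $W'$-algebra with a $\G_n$-action, and $A_m=A'_m\widehat\otimes_{W'}W$. We have $\pi_*E=A'_0[u^{\pm1}]$ and $E^{h\G_n}=S_{K(n)}$.

Let $\Gamma$ be a finite group whose elements of $p$-power order are killed by $p^m$. Let $\Gamma^{(n)}$ be the set of conjugacy classes of homomorphisms $V_m\to\Gamma$. The ring $A'_m$ is a quotient of $E^0(BV_m)$, so restriction defines a $\G_n$-equivariant map
\begin{equation}\label{hkr}
E^*(B\Gamma)\longrightarrow\Map_{GL_n(\Z/p^m)}\bigl(\Gamma^{(n)},A'_m[u^{\pm1}]\bigr).
\end{equation}
By Hopkins--Kuhn--Ravenel \cite{HKR}, the source is finitely generated over $E^*$, and the map is bijective after inverting $p$. Its kernel and cokernel are therefore killed by a power of $p$.

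For $U\subset\G_n$ open, Devinatz--Hopkins \cite{DH} construct a strongly convergent spectral sequence
\begin{equation}\label{descent}
H^s(U,E^t(B\Gamma))\ \Longrightarrow\ (E^{hU})^{s+t}(B\Gamma).
\end{equation}
It has a horizontal vanishing line on a finite page, by the nilpotence theorem of Hopkins--Ravenel (see the appendix of \cite{DH}). It thus remains convergent after tensoring with $\Q$.

\begin{proposition}\label{char}
There are isomorphisms, natural in $\Gamma$ and $U$,
\[(E^{hU})^i(B\Gamma)\otimes\Q\cong\Map_{GL_n(\Z/p^m)}\bigl(\Gamma^{(n)},H^i(U,A'_m)\otimes\Q\bigr).\]
\end{proposition}

\begin{proof}
By \eqref{hkr}, the terms of \eqref{descent} with $t$ odd are torsion. Choose a central element $z\in U\cap(1+p^m\Z_p)$ of infinite order. It acts trivially on $A'_m$, and on $u^j$ by the scalar $z^{\pm j}$. It also acts trivially on the cohomology of $U$. Hence all terms with $t\neq0$ are torsion. The terms with $t=0$ are given by \eqref{hkr}, since invariants under a finite group commute with rational cohomology.
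\end{proof}

\subsection{Changing the residue field}
The functor $P\mapsto P\widehat\otimes_{W'}W$ is exact on countably based profinite $W'$-modules. For $U\subset\mO_D^\times$ open, $\Z_p$ has a resolution by finitely generated free $\Z_p[[U]]$-modules. It follows that $H^i(U,A_m)=H^i(U,A'_m)\widehat\otimes_{W'}W$.

\begin{lemma}\label{residue}
If $(P\widehat\otimes_{W'}W)\otimes\Q$ is finite dimensional over $L$, then it equals $P\otimes_{W'}L$.
\end{lemma}

\begin{proof}
Every finitely generated $W'$-submodule of $W$ lies in a finite free direct summand. So $P\otimes W\to P\widehat\otimes W$ is injective, and $P$ has finite rank. Choose a finitely generated $P_0\subset P$ with $P/P_0$ torsion. The compact group $P/P_0$ is the union of its closed $p^c$-torsion subgroups. By Baire's theorem one of them is open, so $P/P_0$ has finite exponent. We may thus replace $P$ by $P_0$, for which the claim is clear.
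\end{proof}

\subsection{Computing the homotopy groups}

\begin{proof}[Proof of Theorem \ref{main2}]
(i) By Theorem \ref{main1}(ii) and Lemma \ref{residue}, the inclusion $A'_0\subset A'_m$ induces an isomorphism on the rational cohomology of $\mO_D^\times$. Taking Galois invariants, we get the same for $\G_n$. In particular $GL_n(\Z/p^m)$ acts trivially on $H^*(\G_n,A'_m)\otimes\Q$.

Apply Proposition \ref{char} with $U=\G_n$, to $\Gamma$ and to the trivial group. Since \eqref{descent} is multiplicative, $S_{K(n)}^*(B\Gamma)\otimes\Q$ is the module of functions from $\Gamma^{(n)}/GL_n(\Z/p^m)$ to $\pi_{-*}S_{K(n)}\otimes\Q$. The group $GL_n(\Z/p^m)$ acts transitively on the surjections from $V_m$ onto any given quotient group. So taking images identifies $\Gamma^{(n)}/GL_n(\Z/p^m)$ with the set of conjugacy classes of abelian $p$-subgroups of rank at most $n$. Finally, $L_{K(n)}\Sigma^\infty_+B\Gamma$ is self-dual in the $K(n)$-local category (\cite{HS}, \cite{Str}). Its homotopy groups are therefore $S_{K(n)}^{-*}(B\Gamma)$.

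(ii) Apply Proposition \ref{char} to $V_m$ and its subgroups. The essential classes correspond to the functions supported on the surjective homomorphisms $V_m\to V_m$. These form one free orbit of $GL_n(\Z/p^m)$. Hence
\[Z^i_{U,m}\cong H^i(U,A'_m)\otimes_{W'}\ol L,\]
equivariantly for $GL_n(\Z/p^m)\times\mO_D^\times$.

By Lemma \ref{types} and Theorem \ref{main1}(i), the representation $e_m(H^i(U,B_m)\otimes_W\ol L)$ is the right side of the asserted formula. It is finite dimensional, because only finitely many supercuspidal representations of $G/p^\Z$ have $H_m$-fixed vectors. Apply Lemma \ref{residue} to the image of $|H_0/H_m|\,e_m$ on $H^i(U,A'_m)$. This gives
\[e_mZ^i_{U,m}\cong e_m\bigl(H^i(U,A_m)\otimes_W\ol L\bigr).\]
Inducing from $p^\Z\mO_D^\times$ to $D^\times$ replaces $A_m$ by $B_m$, and completes the proof.
\end{proof}

\end{document}
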